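\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\def\R{\mathbf{R}}
\def\E{\mathbb{E}\,}
\def\P{\mathbb{P}}
\def\1{\mathbf{1}}
\def\enddef{\ensuremath{\hfill\diamond}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Stable decompositions of partition functions]{Stable decompositions of partition functions with applications to supercritical chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the stable structure of supercritical multiplicative chaos is forced by the leading order of the free energy. No assumption on the local covariance structure is needed, and the field only has to obey Gaussian integration by parts up to an error of smaller order than its variance.

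Our first theorem decomposes partition functions. If the limiting free energy $f$ has a positive derivative at $\beta$ and $\alpha=2-2f(\beta)/(\beta f'(\beta))<1$, then the partition function asymptotically has an independent positive $\alpha$-stable factor, and weakly correlated regions have independent factors. Our second theorem concludes that all limits of the renormalized exponential of the field are $\alpha$-stable random measures with a random intensity.

As applications, we classify the supercritical limits of all fields, Gaussian or not, that are log-correlated to leading order. For bounded errors we obtain tightness and Poisson--Dirichlet weights. We also check the hypotheses for the characteristic polynomial of a random unitary matrix.
\end{abstract}

\maketitle

\section{Introduction}

Multiplicative chaos theory, founded by Kahane \cite{K}, studies limits of the measures $c_ne^{\beta X_n(x)}dx$, where the $X_n$ approximate a log-correlated field in dimension $d$. For $0<\beta\le\sqrt{2d}$ the limit is a diffuse measure determined by the field. In the supercritical phase $\beta>\sqrt{2d}$ one expects \emph{freezing} \cite{DS,CLD}: the mass condenses on atoms whose sizes are the jumps of a stable subordinator of index $\sqrt{2d}/\beta$.

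To make this precise, let $S_\alpha$, $0<\alpha<1$, be the positive stable variable with $\E e^{-sS_\alpha}=e^{-s^\alpha}$. We call a finite random measure $\mu$ \emph{mixed $\alpha$-stable} if there is a finite random measure $W$, its \emph{intensity}, such that
\begin{equation}\label{eq:mixed}
\E\exp\Big(-\int\varphi\,d\mu\Big)=\E\exp\Big(-\int\varphi^\alpha\,dW\Big)\qquad\text{for all continuous }\varphi\ge0 .
\end{equation}
Madaule, Rhodes and Vargas \cite{MRV} proved convergence to such a measure for the white noise cut-off of a $\star$-scale invariant field, with $W$ a multiple of the critical chaos. Biskup and Louidor \cite{BL} treated the discrete free field, and Bertacco and Hairer \cite{BH} treated convolution approximations. These works rely on independence between scales and on precise control of the field near its maximum.

Junnila, Saksman and Webb \cite{JSW} showed that log-correlated fields with sufficiently regular covariance differ from $\star$-scale invariant ones by H\"older continuous functions, and used this to transfer critical and complex chaos to general fields. They left the supercritical phase open. In \cite[Remark 5.6]{JSW} they point out that freezing is hard to extract from their coupling, and that no coupling may be available for fields that are only asymptotically Gaussian, such as those of random matrix theory.

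In this article we decompose the partition function instead of the field. It turns out that the stable structure requires neither logarithmic correlations nor exact Gaussianity. We measure the distance from a field $X$ to the Gaussian field with covariance $C$ by a number $\Delta(X,C)$, the expected supremum of the error in the Gaussian integration by parts formula (Definition \ref{def:stein}). If $X$ is centered Gaussian with covariance $C'$, then $\Delta(X,C)\le\|C'-C\|_\infty$. We say that the fields $X_n$ are \emph{Gaussian to leading order}, with kernels $C_n$ and scale $t_n\to\infty$, if
\[
\|C_n\|_\infty=O(t_n)\qquad\text{and}\qquad\Delta(X_n,C_n)=o(t_n).
\]

\medskip
\noindent{\bf Theorem A}\quad{\sl Let $X_n$ be Gaussian to leading order, and let $\beta>0$. Let $\sigma_n^1,\dots,\sigma_n^p$ be non-zero measures of mass at most one, with $\sup|C_n|=o(t_n)$ on $\operatorname{supp}\sigma_n^l\times\operatorname{supp}\sigma_n^{l'}$ for $l\ne l'$. Put $Z_n^l(b)=\int e^{bX_n}d\sigma^l_n$. Assume that $t_n^{-1}\log Z_n^l(b)$ converges in probability to a constant $f_l(b)$ for all $b$ near $\beta$, that $f_l'(\beta)$ exists and is positive, and that
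\begin{equation}\label{eq:alpha}
\alpha_l:=2-\frac{2f_l(\beta)}{\beta f_l'(\beta)}<1 .
\end{equation}
Then $\alpha_l>0$, and on a suitable probability space
\[
Z_n^l(\beta)=(1+o(1))\,(W_n^l)^{1/\alpha_l}\,S^l,\qquad l=1,\dots,p .
\]
Here $o(1)$ tends to zero in probability, $S^l$ is distributed as $S_{\alpha_l}$, and $S^1,\dots,S^p$ are independent of each other and of the positive random vector $(W_n^1,\dots,W_n^p)$.}
\medskip

The assumptions control $\log Z_n^l$ only up to $o(t_n)$, while the conclusion has precision $o(1)$. The index is twice the ratio of the relative entropy $\beta f'-f$ to the energy $\beta f'$, and it cannot be lowered (Remark \ref{rem:sharp}). For centered Gaussian fields of variance $O(t_n)$ and probability measures $\sigma_n^l$, concentration and convexity show that the free energy exists along a subsequence and is differentiable outside a countable set. For $p=1$ the theorem is therefore a statement about arbitrary Gaussian partition functions satisfying \eqref{eq:alpha}.

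The independence of the factors yields a description of the limiting measures.

\medskip
\noindent{\bf Theorem B}\quad{\sl Let $X_n$ be Gaussian to leading order on a compact metric space $T$, let $\sigma_n$ be probability measures on $T$, and let $\beta>0$. Assume that
\[
\sup_{\operatorname{dist}(x,y)\ge\delta}|C_n(x,y)|=o(t_n)\qquad\text{and}\qquad \frac1{t_n}\log\int_Ue^{bX_n}d\sigma_n\to f(b)\ \text{ in probability}
\]
for all $\delta>0$, all non-empty open $U\subset T$ and all $b$ near $\beta$. Assume also that $f'(\beta)>0$ exists and $\alpha:=2-2f(\beta)/(\beta f'(\beta))<1$. Then:

\smallskip\noindent{\rm(i)} For any constants $c_n>0$, every subsequential limit in law of $c_ne^{\beta X_n}\sigma_n$ is mixed $\alpha$-stable.

\smallskip\noindent{\rm(ii)} Every subsequential limit in law of the Gibbs measures $e^{\beta X_n}\sigma_n/\int e^{\beta X_n}d\sigma_n$ is distributed as $\mu/\mu(T)$, where $\mu$ is mixed $\alpha$-stable and its intensity is a random probability measure.}
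\medskip

For Gaussian fields we also show that the intensity transforms under shifts of the field as a chaos with parameter $\alpha\beta$ (Proposition \ref{pr:shift}). In the log-correlated case $f(\beta)=\beta\sqrt{2d}-d$, so $\alpha\beta$ is the critical value $\sqrt{2d}$.

Theorems A and B are proved in Sections \ref{se:A} and \ref{se:B}, and the remaining sections contain applications. Theorem \ref{th:log} states that the supercritical limits of fields that are log-correlated to leading order are exactly the mixed $\sqrt{2d}/\beta$-stable measures. In particular the intensity cannot be identified in this generality, and we make no claim of uniqueness of the limit. When the error $\Delta$ is bounded, we obtain tightness with an explicit normalization, a diffuse intensity and Poisson--Dirichlet weights. This covers all standard approximations in the sense of \cite[Definition 2.1]{JSW}. Theorem \ref{th:cue} applies Theorem B to the characteristic polynomial of a Haar unitary matrix on the unit circle.

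Several earlier works are close in spirit. Bates and Chatterjee \cite{BC} deduced localization of general Gaussian Gibbs measures from the free energy, without determining the law of the weights. Poisson--Dirichlet statistics were obtained from the Ghirlanda--Guerra identities \cite{GG} by Arguin and Zindy \cite{AZ} for a log-correlated field and by Ouimet \cite{O} for a random Euler product. Ganguly and Nam \cite{GN} proved them for Gaussian lattice fields with logarithmic covariance up to bounded errors. Those arguments use that overlaps are asymptotically $0$ or $1$, which can fail in Theorem A. Our proof uses a variant of the Ghirlanda--Guerra identities in which the direction of integration by parts solves a convex minimization problem depending on all the replicas. This choice of nearest points was suggested by Rogers' dissection of polytopes \cite{Ro}.

\section{Preliminaries}

\subsection{Approximate integration by parts}

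A \emph{field} is a random continuous function with integrable values on a compact metric space $T$. In Theorem A the space may depend on $n$. A \emph{kernel} is a continuous, symmetric, positive semi-definite function on $T\times T$. For vectors and matrices, $\|\cdot\|_1$ and $\|\cdot\|_\infty$ are the sum and the maximum of the absolute values of the entries. The class $C_b^1$ consists of the bounded functions with bounded continuous gradient. Spaces of finite measures carry the weak topology.

\begin{definition}\label{def:stein}
For a field $X$ and a kernel $C$, let $\Delta(X,C)$ be the infimum of the numbers $\Delta$ with the following property. For any $z_1,\dots,z_N\in T$, write $X=(X_i)=(X(z_i))$ and $C=(C(z_i,z_j))$. Then there are a random vector $R$ and a random matrix $\tau$, defined on the same probability space as $X$, such that
\begin{equation}\label{eq:stein}
\E(X_i-R_i)F(X)=\sum_j\E\tau_{ij}\,\partial_jF(X)\quad\text{for all }i\text{ and }F\in C_b^1(\R^N),
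\end{equation}
and $\E(\|R\|_\infty+\|\tau-C\|_\infty)\le\Delta$.\enddef
\end{definition}

When $R=0$, the matrix $\tau$ is known as a Stein kernel. The next lemma is our substitute for the formula for Gaussian exponential moments.

\begin{lemma}\label{le:exp}
Let the vector $X$ and $C,\Delta$ be as in Definition \ref{def:stein}. For $x$ in a finite set, let $\lambda_x\in\R^N$ and $\rho_x>0$ be deterministic, with $\|\lambda_x\|_1\le B$ and $\sum_x\rho_x\le1$. Then
\[
\E\log\Big(1+\sum_x\rho_xe^{\lambda_x\cdot X-\frac12\lambda_x\cdot C\lambda_x}\Big)\le\log2+(B+B^2)\Delta .
\]
\end{lemma}

\begin{proof}
Let $g(s)$ be the left side with $s\lambda_x$ in place of $\lambda_x$. Let $p_x$ be the corresponding $x$-th summand divided by the argument of the logarithm, and put $\bar\lambda=\sum_xp_x\lambda_x$. Then $\nabla p_x=sp_x(\lambda_x-\bar\lambda)$, so \eqref{eq:stein} gives
\begin{align*}
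g'(s)&=\E\sum_xp_x(\lambda_x\cdot X-s\lambda_x\cdot C\lambda_x)\\
&=\E\Big[\bar\lambda\cdot R+s\sum_xp_x\,\lambda_x\cdot(\tau-C)\lambda_x-s\,\bar\lambda\cdot\tau\bar\lambda\Big].
\end{align*}
As $\bar\lambda\cdot C\bar\lambda\ge0$, this is at most $(B+2sB^2)\Delta$. Integrate over $[0,1]$ and use $g(0)\le\log 2$.
\end{proof}

For the applications we also need a comparison by interpolation, as in \cite{NPV}.

\begin{lemma}\label{le:compare}
Let $X$ be a field, $Y$ a centered Gaussian field with covariance $C$, and $\rho$ a finite non-zero measure on $T^k$. Put $L(X)=\log\int e^{\beta(X(x_1)+\dots+X(x_k))}d\rho$. For $u\in\R$ and $r\ge1$,
\[
\P(L(X)>u+r)\le\P(L(Y)>u)+c\,\Delta(X,C)/r,
\]
where $c=c(\beta,k)$. The same holds with $L(X)$ and $L(Y)$ interchanged.
\end{lemma}

\begin{proof}
Let $\chi$ increase smoothly from $0$ on $(-\infty,u]$ to $1$ on $[u+r,\infty)$, with $|\chi'|+|\chi''|\le c/r$, and put $H=\chi\circ L$. It suffices to bound $|\E H(X)-\E H(Y)|$. By continuity of the fields and bounded convergence, we may assume that $\rho$ has finite support. Then $\|\nabla L\|_1\le\beta k$ and $\|\nabla^2L\|_1\le2\beta^2k^2$, whence $\|\nabla H\|_1+\|\nabla^2H\|_1\le c/r$. Take $Y$ independent of $(X,R,\tau)$. Integration by parts in both fields gives
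\[
\frac d{ds}\E H(\sqrt sX+\sqrt{1-s}\,Y)=\frac1{2\sqrt s}\E R\cdot\nabla H+\frac12\sum_{i,j}\E(\tau_{ij}-C_{ij})\partial_i\partial_jH ,
\]
and we integrate over $s\in(0,1)$.
\end{proof}

\subsection{Stable random measures}

A measure satisfying \eqref{eq:mixed} is obtained by summing $s\delta_x$ over the points $(x,s)$ of a process which, given $W$, is Poisson with intensity $W(dx)\,\alpha s^{-1-\alpha}ds/\Gamma(1-\alpha)$. If $W\ne0$ almost surely, scaling shows that the law of $G=\mu/\mu(T)$ depends only on the law of $\widehat W=W/W(T)$.

The ranked and normalized sizes $s$ have the Poisson--Dirichlet law $\mathrm{PD}(\alpha)$, under which the expected sum of squares is $1-\alpha$ \cite{PY}. Given $W$, the locations are independent samples from $\widehat W$, independent of the sizes. Hence
\begin{equation}\label{eq:diag}
\E\sum_xG(\{x\})^2=1-\alpha+\alpha\,\E\sum_x\widehat W(\{x\})^2 .
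\end{equation}

\begin{lemma}\label{le:closed}
The map from the law of $W$ to the law of $\mu$ is continuous and injective, and has closed range. The laws of $\mu/\mu(T)$, as $W$ ranges over random probability measures, form a compact set.
\end{lemma}

\begin{proof}
Continuity and injectivity follow from \eqref{eq:mixed}, since Laplace functionals determine both laws and convergence in law. If $\mu_j$ converges in law, then $\E e^{-s^\alpha W_j(T)}=\E e^{-s\mu_j(T)}$ tends to one as $s\to0$, uniformly in $j$. So the $W_j$ are tight, and the range is closed. The last set is a continuous image of the compact set of laws of random probability measures on $T$.
\end{proof}

Write $\mathcal E_\kappa$ for an exponential variable of rate $\kappa$. For $a\in(0,1)$, let $\zeta_1,\zeta_2,\dots$ be independent, with $\zeta_k=0$ with probability $a$ and $\zeta_k=\mathcal E_{ka}$ otherwise. For imaginary $s$ we have
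\[
\E e^{s\zeta_k}=\frac{1-s/k}{1-s/(ka)},\qquad \E S_a^s=\frac{\Gamma(1-s/a)}{\Gamma(1-s)},\qquad\prod_{k\le K}\Big(1-\frac sk\Big)\sim\frac{K^{-s}}{\Gamma(1-s)} .
\]
These classical formulas give, with independent summands,
\begin{equation}\label{eq:zeta}
\zeta_k+\mathcal E_k\overset{\rm law}=\mathcal E_{ka},\qquad\qquad\sum_{k\le K}\zeta_k-\Big(\frac1a-1\Big)\log K\ \xrightarrow[K\to\infty]{\rm law}\ \log S_a .
\end{equation}

\section{Decomposition of partition functions: Proof of Theorem A}\label{se:A}

We will split the variables $\zeta_1,\zeta_2,\dots$ off $\log Z_n^l$ one at a time. The $k$-th of them comes from an integration by parts involving $k$ samples from the Gibbs measure.

We begin with some reductions, and suppress $n$ from the notation. Replacing $X$ by $\beta X$, we take $\beta=1$. Since $X$ is continuous, we can replace $\sigma^l$ by a finitely supported measure of the same mass on $\operatorname{supp}\sigma^l$, so that $\log Z^l(b)$ changes by $o(1)$ in probability for every $b$. Thus $X$ is a vector indexed by a finite disjoint union $I_1\cup\dots\cup I_p$, with weights $\sigma_i>0$. We fix $R$ and $\tau$ as in \eqref{eq:stein}, with $\E(\|R\|_\infty+\|\tau-C\|_\infty)=o(t)$. Adding the identity matrix to $C$ preserves the assumptions, so we take $C$ positive definite.

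Put $Z_l=\sum_{i\in I_l}\sigma_ie^{X_i}$, and $G_i=\sigma_ie^{X_i}/Z_l$ for $i\in I_l$. Given $X$, let $x_j^l$, for $l\le p$ and $j\ge1$, be independent \emph{replicas}, with $x_j^l$ having law $(G_i)_{i\in I_l}$. In this section $\P$ and $\E$ include the replicas, and \emph{w.h.p.} means with probability tending to one as $n\to\infty$.

Fix a block $l$ and abbreviate
\[
x_j=x_j^l,\qquad f=f_l(1),\qquad m=f_l'(1),\qquad h=m-f,\qquad\alpha=\alpha_l=2h/m .
\]
Let $\eta>0$. The Gibbs mass of $\{i\in I_l:\pm(X_i-mt)>\eta t\}$ is at most $e^{-\delta\eta t\mp\delta mt}Z^l(1\pm\delta)/Z^l(1)$. By differentiability, this tends to zero in probability when $\delta>0$ is small. So for fixed $k$, w.h.p.
\begin{equation}\label{eq:good}
|\log Z_l-ft|\le\eta t\qquad\text{and}\qquad|X_{x_j}-mt|\le\eta t\quad(j\le k+1).
\end{equation}

Next let $\lambda_x$, $x\in I_l^k$, be any deterministic vectors with $\|\lambda_x\|_1$ bounded uniformly in $x$ and $n$. We claim that $\lambda=\lambda_{(x_1,\dots,x_k)}$ satisfies w.h.p.
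\begin{equation}\label{eq:entropy}
\lambda\cdot X-\tfrac12\lambda\cdot C\lambda\le k(h+3\eta)t .
\end{equation}
Indeed, \eqref{eq:good} implies $G_{x_j}\le\sigma_{x_j}e^{(h+2\eta)t}$. Given $X$, the probability that \eqref{eq:good} holds and \eqref{eq:entropy} fails is therefore at most
\[
e^{-k\eta t}\sum_{x\in I_l^k}\sigma_{x_1}\cdots\sigma_{x_k}\,e^{\lambda_x\cdot X-\frac12\lambda_x\cdot C\lambda_x}.
\]
By Lemma \ref{le:exp} and Markov's inequality, the sum is w.h.p. at most $e^{k\eta t/2}$. This proves the claim.

As a first consequence, choose $c_0$ with $\|C\|_\infty\le c_0t$, take $k=1$, and let $\lambda_x$ be $m/c_0$ times the $x$-th coordinate vector. Letting $\eta\to0$ in \eqref{eq:good} and \eqref{eq:entropy} gives $h\ge m^2/(2c_0)$. Thus $\alpha>0$.

We now construct the direction $C\lambda$ in which we will integrate by parts. It raises the field by about $mt$ at $k$ given replicas, and by at most about $mt$ at a further replica. Its cost $\lambda\cdot X$ is at most about $2kht$.

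\begin{lemma}\label{le:direction}
Fix $k\ge1$ and $\eta>0$. There are deterministic vectors $\lambda_x$, $x\in I_l^k$, supported in $I_l$ and with uniformly bounded $\|\lambda_x\|_1$, such that $\lambda=\lambda_{(x_1,\dots,x_k)}$ satisfies w.h.p.
\[
0\le\lambda\cdot X\le2k(h+3\eta)t,\qquad\min_{j\le k}(C\lambda)_{x_j}\ge(m-2\eta)t,\qquad(C\lambda)_{x_{k+1}}\le(m+5\eta)t .
\]
\end{lemma}

\begin{proof}
In this proof all vectors and matrices are restricted to $I_l$. Consider the closed convex set
\[
Q_x=\Big\{y\in\R^{I_l}:\ \min_{j\le k}y_{x_j}\ge(m-2\eta)t,\quad\log\sum_i\sigma_ie^{y_i}\le(f+2\eta)t\Big\}.
\]
If it is empty, put $\lambda_x^0=0$. Otherwise let $y_x$ minimize $y\cdot C^{-1}y$ on $Q_x$, and put $\lambda_x^0=C^{-1}y_x$. By convexity,
\begin{equation}\label{eq:projection}
\lambda_x^0\cdot y\ge\lambda_x^0\cdot C\lambda_x^0\qquad\text{for all }y\in Q_x .
\end{equation}
Let $B=1+2k(h+3\eta)/\eta$ and $\lambda_x=\lambda_x^0/\max(1,\|\lambda_x^0\|_1/B)$.

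Suppose that \eqref{eq:good} and \eqref{eq:entropy} hold, and let $x=(x_1,\dots,x_k)$. By \eqref{eq:good}, the set $Q_x$ contains every $y$ with $\|y-X\|_\infty\le\eta t$. Apply \eqref{eq:projection} to $y=X-\eta t\operatorname{sign}\lambda_x^0$. The resulting inequality survives multiplication of $\lambda_x^0$ by a factor in $(0,1]$, so
\[
\lambda\cdot X\ge\lambda\cdot C\lambda+\eta t\|\lambda\|_1\ge0 .
\]
Inserting this upper bound for $\lambda\cdot C\lambda$ into \eqref{eq:entropy} gives
\[
\lambda\cdot X+\eta t\|\lambda\|_1\le2k(h+3\eta)t .
\]
This proves the first assertion. It also shows that $\|\lambda\|_1<B$. Hence $\lambda=\lambda_x^0$ and $C\lambda\in Q_x$, which proves the second.

Finally, suppose that $C\lambda\in Q_x$ and $\log Z_l\ge(f-\eta)t$. These conditions do not involve $x_{k+1}$. The Gibbs mass of the indices with $X_i\le(m+\eta)t$ and $(C\lambda)_i>(m+5\eta)t$ is then at most
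\[
e^{(m+\eta)t-(f-\eta)t}\,e^{-(m+5\eta)t}\sum_i\sigma_ie^{(C\lambda)_i}\le e^{-\eta t}.
\]
Together with \eqref{eq:good}, this gives the third assertion.
\end{proof}

To iterate the integration by parts we need a class of weights that is preserved by it. A \emph{weight of order} $(k_1,\dots,k_p)$ is a sequence of functions $\Phi=\Phi_n(\mathbf x,X)$ of the field and of the replicas $\mathbf x=(x_j^{l'})_{l'\le p,\,j\le k_{l'}}$, continuously differentiable in $X$, such that
\[
0\le\Phi\le c\qquad\text{and}\qquad\|\nabla_X\Phi\|_1\le c/t
\]
with $c$ independent of $n$. Let $L=(\log Z_1,\dots,\log Z_p)$. For any bounded random variable $\Phi$, define a signed measure on $\R^p$ by $M_\Phi(\varphi)=\E[\Phi\,\varphi(L)]$. It is positive when $\Phi$ is a weight.

Put $\|\varphi\|=\sup|\varphi|+\sup\|\nabla\varphi\|_1$. For two sequences of measures we write $M\approx M'$ if $M(\varphi)-M'(\varphi)\to0$ uniformly over $\varphi\in C_b^1(\R^p)$ with $\|\varphi\|\le1$. Convolution with a probability measure preserves this relation.

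\begin{lemma}\label{le:step}
Let $a\in(\alpha_l,1)$, and let $\Phi$ be a weight of order $(k_1,\dots,k_p)$ with $k_l=k\ge1$. Let $\pi_k$ and $\epsilon_k$ be the laws of $\zeta_k\mathbf e_l$ and $\mathcal E_k\mathbf e_l$, where $\mathbf e_l$ is the $l$-th coordinate vector of $\R^p$. There are weights $\Phi',\Phi''$, whose order is obtained by increasing $k_l$ by one, such that
\[
M_\Phi\approx\pi_k*(M_{\Phi'}+\epsilon_k*M_{\Phi''}).
\]
\end{lemma}

\begin{proof}
Define $\eta$ by $a=\alpha+14\eta/m$, and take $\lambda$ from Lemma \ref{le:direction}. Put
\[
w=\frac{\lambda}{(m+5\eta)t},\qquad v=(Cw)\1_{I_l},\qquad A=w\cdot X+\sum_{j\le k}(1-v_{x_j}),\qquad r=1-v_{x_{k+1}} .
\]
Then $\|w\|_1=O(1/t)$ and $\|v\|_\infty=O(1)$, uniformly in the replicas. By Lemma \ref{le:direction}, there is a constant $c_1$ such that w.h.p.
\begin{equation}\label{eq:signs}
r\ge0\qquad\text{and}\qquad-c_1\le A\le k\,\frac{2(h+3\eta)+7\eta}{m+5\eta}\le ka-\frac{k\eta}m .
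\end{equation}
Choose a smooth $\kappa:\R\to[0,1]$ that equals one on $[-c_1,ka-k\eta/m]$ and has compact support in $(-\infty,ka]$. Then $\Psi=\Phi\,\kappa(A)$ is a weight of the same order as $\Phi$, and $M_\Psi\approx M_\Phi$.

Let $\varphi\in C_b^1(\R^p)$. Fix a value $\mathbf x$ of the replicas on which $\Psi$ depends, so that $w$ and $v$ are deterministic. Let $G(\mathbf x)$ be the product of the Gibbs weights of its entries, and put
\[
F(X)=\varphi(L)\,\Psi(\mathbf x,X)\,G(\mathbf x).
\]
Since $\|\nabla\log Z_{l'}\|_1=1$ for each $l'$, we have $|F|+\|\nabla F\|_1\le c\|\varphi\|G(\mathbf x)$. Multiply \eqref{eq:stein} by $w_i$ and sum over $i$. The entries of $C$ between different blocks are $o(t)$, so
\begin{equation}\label{eq:ibp}
\big|\E(w\cdot X)F-\E\partial_vF\big|\le\frac{c\|\varphi\|}t\,\E\big[G(\mathbf x)\big(\|R\|_\infty+\|\tau-C\|_\infty+o(t)\big)\big],
\end{equation}
where $\partial_v$ is the derivative in the direction $v$. As $\sum_{\mathbf x}G(\mathbf x)=1$, the right sides sum to $o(1)\|\varphi\|$.

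Write $\bar v=\sum_{i\in I_l}G_iv_i$, which is the conditional mean of $1-r$ given $X$ and $\mathbf x$. Then
\[
\partial_vL=\bar v\,\mathbf e_l,\qquad\partial_vG(\mathbf x)=G(\mathbf x)\Big(\sum_{j\le k}v_{x_j}-k\bar v\Big),\qquad\partial_v\Psi=O(1/t).
\]
Summing \eqref{eq:ibp} over $\mathbf x$ thus gives
\[
M_{\Psi A}(\varphi)=M_\Psi(\partial_l\varphi)+M_{\Psi r}(k\varphi-\partial_l\varphi)+o(1)\|\varphi\|,
\]
which we rewrite as
\begin{equation}\label{eq:key}
M_\Psi(ka\varphi-\partial_l\varphi)=M_{\Psi r}(k\varphi-\partial_l\varphi)+M_{\Psi(ka-A)}(\varphi)+o(1)\|\varphi\| .
\end{equation}

Given $\psi\in C_b^1(\R^p)$, take $\varphi(y)=\int_0^\infty e^{-kas}\psi(y+s\mathbf e_l)\,ds$. Then $\|\varphi\|\le\|\psi\|/(ka)$ and $ka\varphi-\partial_l\varphi=\psi$. The definition of $\zeta_k$ and the first identity in \eqref{eq:zeta} give
\begin{align*}
(k\varphi-\partial_l\varphi)(y)&=\psi(y)+k(1-a)\varphi(y)=a^{-1}\,\E\psi(y+\zeta_k\mathbf e_l),\\
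\varphi(y)&=(ka)^{-1}\,\E\psi\big(y+(\zeta_k+\mathcal E_k)\mathbf e_l\big).
\end{align*}
By \eqref{eq:signs} and boundedness, we may replace $r$ by its positive part $r_+$ in \eqref{eq:key}. The lemma follows with
\[
\Phi'=\Psi r_+/a,\qquad\Phi''=\Psi\,(ka-A)/(ka).
\]
Both are weights. Indeed, $r$ is a bounded function of the replicas alone, and $s\mapsto\kappa(s)(ka-s)$ is smooth, non-negative and compactly supported.
\end{proof}

\begin{proof}[Proof of Theorem A]
Fix $K\ge1$ and $a_l\in(\alpha_l,1)$. The law of $L$ is $M_1$, where the constant $1$ is viewed as a weight of order $(1,\dots,1)$. For each block in turn, apply Lemma \ref{le:step} with $k=1,\dots,K$, each time to all the finitely many weights produced so far. We obtain
\[
\operatorname{law}(L)\approx\pi*\nu_n .
\]
Here $\nu_n$ is a positive measure, and $\pi$ is the product over $l$ of the laws of $\zeta_1+\dots+\zeta_K$ with parameter $a_l$. Testing against the constant function shows that the mass of $\nu_n$ tends to one, so we may normalize it.

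Let $\pi_*$ be the law of $(\log S^1,\dots,\log S^p)$. By \eqref{eq:zeta}, a translate of $\pi$ is arbitrarily close to $\pi_*$ in the bounded Lipschitz metric $d_{\rm BL}$ when the $a_l$ are close to $\alpha_l$ and $K$ is large. This metric is translation invariant and does not increase under convolution with a probability measure. Also, by mollification, $\approx$ means that $d_{\rm BL}$ tends to zero. Consequently
\[
\inf_\nu d_{\rm BL}\big(\operatorname{law}(L),\pi_**\nu\big)\to0,
\]
where $\nu$ ranges over probability measures on $\R^p$. Strassen's theorem now provides a coupling in which $L-(\log S^l)_l-V_n\to0$ in probability, with $V_n$ independent of $(S^l)_l$. Take $W_n^l=e^{\alpha_lV_n^l}$.
\end{proof}

\begin{remark}\label{rem:sharp}
Take $\lfloor e^{ht}\rfloor$ independent centered Gaussians of variance $t$ with the uniform measure, and let $\beta>\sqrt{2h}$. Then $f(\beta)=\beta\sqrt{2h}-h$ and $\alpha=\sqrt{2h}/\beta$. The normalized partition function converges in law to $S_\alpha$ \cite{BKL}. This limit has all moments of order in $(0,\alpha)$, so it has no stable factor of smaller index.

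Now take the sum $X'(i)+X''(j)$ of two independent such models, each with $t/2$ in place of $t$. The free energy is unchanged, but the limit is a product of two independent copies of $S_\alpha$, and the overlap $1/2$ has positive limiting probability. So the free energy does not determine the overlap structure, although it does force the stable factor.\enddef
\end{remark}

\section{Limits of Gibbs measures: Proof of Theorem B}\label{se:B}

\begin{proof}[Proof of Theorem B]
Let $\mu_n$ denote the measures in (i) or (ii), and pass to a subsequence along which $\mu_n\to\mu$ in law. Fix $\varepsilon\in(0,1/2)$. Cover $T$ by finitely many open balls $B(z_j,r_j)$ with $r_j<\varepsilon$, whose spheres almost surely have no $\mu$-mass. This excludes only countably many radii for each center. The closed sets
\[
N_\delta=\{x:\ |\operatorname{dist}(x,z_j)-r_j|\le\delta\text{ for some }j\}
\]
decrease to the union of the spheres as $\delta\to0$. Fix $\delta$ with $\P(\mu(N_\delta)\ge\varepsilon)<\varepsilon$. By the portmanteau theorem, the same bound holds for $\mu_n$ when $n$ is large.

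The signs of $\operatorname{dist}(x,z_j)-r_j$ split $T\setminus N_\delta$ into non-empty open sets $U_1,\dots,U_p$, of diameter at most $2\varepsilon$ and at mutual distance at least $2\delta$. Theorem A applies to the restrictions of $\sigma_n$ to these sets. Pick $y_l\in U_l$ and put
\[
\nu_n=\sum_l(W_n^l)^{1/\alpha}S^l\,\delta_{y_l}.
\]
This measure is mixed $\alpha$-stable, with intensity $\sum_lW_n^l\delta_{y_l}$.

For large $n$, with probability at least $1-2\varepsilon$, the bounded Lipschitz distance from $\mu_n$ to $c_n\nu_n$ in case (i), or to $\nu_n/\nu_n(T)$ in case (ii), is at most $c\varepsilon(1+\mu_n(T))$ for an absolute constant $c$. The total masses are tight. Letting $\varepsilon\to0$, we conclude by Lemma \ref{le:closed}.
\end{proof}

In the Gaussian case we can relate the intensity to the field. One may think of $\xi$ below as the coordinates of a limiting field. Identity \eqref{eq:shift} is the shift relation by which Shamov \cite{S} defines Gaussian multiplicative chaos, here in law and without any integrability requirement.

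\begin{proposition}\label{pr:shift}
In Theorem B, suppose that $X_n$ is centered Gaussian with covariance $C_n$, and is jointly Gaussian with a sequence $\xi=(\xi_j)$ of independent standard Gaussians. Assume that $\E\xi_jX_n(\cdot)\to g_j$ uniformly on $T$ for each $j$, and that $(\xi,c_ne^{\beta X_n}\sigma_n)\to(\xi,\mu)$ in law. Then one can adjoin a random measure $W$ so that, given $(\xi,W)$, the measure $\mu$ is $\alpha$-stable with intensity $W$. Moreover,
\begin{equation}\label{eq:shift}
\E F(\xi+u,e^{\alpha\beta g}W)=\E e^{u\cdot\xi-|u|^2/2}F(\xi,W),\qquad g=\sum_ju_jg_j,
\end{equation}
for all bounded measurable $F$ and all finitely supported $u$.
\end{proposition}

\begin{proof}
Let $\psi$ be a $C_b^1$ function of finitely many $\xi_j$, with $\inf\psi>0$ and $\E\psi=1$. Under $\psi\,d\P$, formula \eqref{eq:stein} holds with $\tau=C_n$ and
\[
R(x)=\sum_j\E[\xi_jX_n(x)]\,\partial_j\log\psi=O(1).
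\]
The free energy is unchanged, so $\mu$ is mixed $\alpha$-stable under $\psi\,d\P$. Such $\psi$ are dense in $L^1$ among $\xi$-measurable probability densities. By Lemma \ref{le:closed}, the law of $\mu$ conditioned on any $\xi$-measurable event of positive probability is therefore mixed $\alpha$-stable. By martingale convergence along finite partitions generating $\sigma(\xi)$, the same holds almost surely for the conditional law $P_\xi$ of $\mu$ given $\xi$.

The map in Lemma \ref{le:closed} is a continuous injection of Polish spaces, so it has a Borel inverse on its range. Applying this inverse to $P_\xi$ defines the conditional law of $W$ given $\xi$.

Passing to the limit in the Cameron--Martin formula gives
\[
\E F(\xi+u,e^{\beta g}\mu)=\E e^{u\cdot\xi-|u|^2/2}F(\xi,\mu).
\]
Equivalently, $P_{\xi+u}$ is almost surely the image of $P_\xi$ under multiplication by $e^{\beta g}$. By \eqref{eq:mixed}, this operation multiplies the intensity by $e^{\alpha\beta g}$. Injectivity now yields \eqref{eq:shift}.
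\end{proof}

\section{Supercritical multiplicative chaos}

Let $T=[0,1]^d$, $\beta>\sqrt{2d}$ and $\alpha=\sqrt{2d}/\beta$. Fix a smooth, non-negative, compactly supported positive definite function $k_0$ with $k_0(0)=1$. Let $(Y_t)_{t\ge0}$ be the associated $\star$-scale invariant cut-off. It is centered Gaussian, has independent increments in $t$, and has covariance
\[
K_t(x,y)=\int_0^tk_0(e^u(x-y))\,du=\min\Big(t,\log\frac1{|x-y|}\Big)+O(1).
\]
Put $\gamma_t=t^{3/(2\alpha)}e^{-(\beta\sqrt{2d}-d)t}$. By \cite[Theorem 2.2 and Corollary 2.3]{MRV},
\begin{equation}\label{eq:mrv}
\gamma_te^{\beta Y_t}dx\ \text{ converges in law to a mixed $\alpha$-stable measure with intensity }c\,M' .
\end{equation}
Here $c>0$ is a constant and $M'$ is the critical chaos. By \cite{DRSV}, $M'$ is a function of $(Y_t)$, is diffuse and has full support, and the critical chaos of $(Y_{s+t}-Y_s)_{t\geq 0}$ is $e^{ds-\sqrt{2d}\,Y_s}M'$.

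\begin{theorem}\label{th:log}
Let $X_n$ be fields on $T$ and let $t_n\to\infty$.

\smallskip\noindent{\rm(i)} If $\Delta(X_n,K_{t_n})=o(t_n)$, both conclusions of Theorem B hold with Lebesgue measure and $\alpha=\sqrt{2d}/\beta$. Conversely, every mixed $\alpha$-stable measure on $T$ is the limit in law of $c_ne^{\beta X_n}dx$ for some such sequence and some constants $c_n$.

\smallskip\noindent{\rm(ii)} If $\Delta(X_n,K_{t_n})=O(1)$, the measures $\mu_n=\gamma_{t_n}e^{\beta X_n}dx$ are tight. Every subsequential limit is mixed $\alpha$-stable, with an intensity that is almost surely diffuse and of full support. The ranked atoms of every subsequential limit of the Gibbs measures have law $\mathrm{PD}(\alpha)$.
\end{theorem}

\begin{proof}
(i) Let $U\subset T$ be non-empty and open. By \eqref{eq:mrv}, the variables $\log\int_U\gamma_{t_n}e^{\beta Y_{t_n}}dx$ are tight. This holds for every $\beta>\sqrt{2d}$. Lemma \ref{le:compare} with $r=\varepsilon t_n$ then shows that $X_n$ has free energy $f(b)=b\sqrt{2d}-d$ on $U$ for $b>\sqrt{2d}$. Since $K_t$ is bounded away from the diagonal uniformly in $t$, Theorem B applies, and its index is $\sqrt{2d}/\beta$.

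For the converse, take the prescribed intensity $W$ independent of $(Y_t)$. Let $V$ be a bounded random element of $C(T)$, measurable with respect to $W$ and $(Y_u)_{u\le s}$ for some $s$. For $t\ge s$, the field $Y_t+V$ is the sum of the independent fields $Y_t-Y_s$ and $Y_s+V$. Hence
\[
\Delta(Y_t+V,K_t)\le s+\E\|Y_s+V\|_\infty .
\]
The field $Y_t-Y_s$ is the cut-off at time $t-s$ associated with $k_0(e^s\cdot)$, and \eqref{eq:mrv} applies to it. So suitable constant multiples of $e^{\beta(Y_t+V)}dx$ converge in law to the mixed $\alpha$-stable measure with intensity $e^{\sqrt{2d}\,V}M'$.

These intensities approximate $W$ in probability. Indeed, let $(\varphi_j)$ be a finite continuous partition of unity by non-zero functions with small supports, and let $\varepsilon$ be small. Then $DM'$ is close to $W$, where
\[
D=\sum_j\varphi_j\,\frac{W(\varphi_j)+\varepsilon}{M'(\varphi_j)},
\]
and $\log D$ is a limit in probability, in $C(T)$, of functions $\sqrt{2d}\,V$ as above. Lemma \ref{le:closed} and a diagonal choice, with $t_n$ growing fast enough, finish the proof of (i).

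\smallskip
(ii) Lemma \ref{le:compare} with large fixed $r$ shows that $\log\mu_n(U)$ is tight for every non-empty open $U\subset T$. This gives tightness of $\mu_n$, and full support of every limit $\mu$ and hence of its intensity $W$. Every limit of the Gibbs measures is of the form $G=\mu/\mu(T)$, so it remains to prove that $W$ is diffuse. By \eqref{eq:diag}, it suffices to show that $\E\sum_xG(\{x\})^2\le1-\alpha$.

Write $t=t_n$. Let $x,y$ be conditionally independent samples from the Gibbs measure of $X_n$, and put $q=K_t(x,y)/t\in[0,1]$. We first claim that
\begin{equation}\label{eq:overlap}
\E q\to1-\alpha .
\end{equation}
Let $\kappa$ be smooth, compactly supported, and equal to one near $\sqrt{2d}$. For a finitely supported base measure with Gibbs weights $G_i$, apply \eqref{eq:stein} to $F=\kappa(X_i/t)G_i$ and sum over $i$. This gives
\[
\E X_n(x)\,\kappa(X_n(x)/t)=\beta t\,\E\kappa(X_n(x)/t)(1-q)+O(1),
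\]
uniformly in the base measure. By bounded convergence it also holds for Lebesgue measure. As in \eqref{eq:good}, $X_n(x)/t\to\sqrt{2d}$ in probability, and \eqref{eq:overlap} follows. The same argument applies to $Y_t$.

Fix $\varepsilon\in(0,1)$, and let
\[
E_{n,\delta}=\{(x,y):|x-y|\le\delta,\ q<1-\varepsilon\}.
\]
Below we let $n\to\infty$ first and then $\delta\to0$. Since $q=o(1)$ uniformly on $|x-y|>\delta$,
\[
\varepsilon\1_{E_{n,\delta}}\le\1_{\{|x-y|\le\delta\}}-q+o(1).
\]
For the field $Y_t$, the expectation of the right side tends to zero. This follows from \eqref{eq:overlap}, \eqref{eq:mrv} and \eqref{eq:diag}, because $M'$ is diffuse. Therefore
\[
\gamma_t^2\iint_{E_{n,\delta}}e^{\beta(Y_t(x)+Y_t(y))}dx\,dy\to0\qquad\text{in probability}.
\]
Lemma \ref{le:compare}, with $k=2$ and arbitrarily large fixed $r$, gives the same statement for $X_n$. As $\log\mu_n(T)$ is tight, the samples from the Gibbs measure of $X_n$ satisfy $\P((x,y)\in E_{n,\delta})\to0$. Finally,
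\[
\1_{\{|x-y|<\delta\}}\le\1_{E_{n,\delta}}+q/(1-\varepsilon).
\]
The portmanteau theorem and \eqref{eq:overlap} now give $\E\sum_xG(\{x\})^2\le(1-\alpha)/(1-\varepsilon)$, and we let $\varepsilon\to0$.
\end{proof}

\begin{remark}
Part (ii) applies to every sequence of continuous centered Gaussian fields with covariance $-\log\max(|x-y|,e^{-t_n})+O(1)$. The bounded term need not converge. A non-Gaussian example on $[0,1]$ is the field of the random Euler product,
\[
X_n(x)=\sqrt2\sum_{p\le n}p^{-1/2}\cos(\theta_p-x\log p),
\]
where $p$ runs over the primes and the $\theta_p$ are independent uniform angles. Integration by parts in each angle gives \eqref{eq:stein} with $R=0$ and
\[
\tau(x,y)=\sum_{p\le n}\frac{\cos((x-y)\log p)}p-\sum_{p\le n}\frac{\cos(2\theta_p-(x+y)\log p)}p .
\]
By the prime number theorem, the first sum is $K_{\log\log n}(x,y)+O(1)$. The second, as a function of $x+y$, has bounded mean square norm in $H^1([0,2])$, and hence bounded expected supremum.\enddef
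\end{remark}

\section{Characteristic polynomials of random unitary matrices}

We finish by checking the hypotheses for a field of the kind mentioned in \cite[Remark 5.6]{JSW}. Let $U$ be Haar distributed in $U(N)$, with eigenangles $\theta_j$, and put $P(z)=\det(1-zU^*)$. Much finer information on the extremes of $P$ is available through the independence of the Verblunsky coefficients \cite{PZ}. Our purpose is to show that one integration by parts and crude uniform bounds already give the stable structure.

\begin{theorem}\label{th:cue}
Let $\gamma>2$. For any constants $c_N>0$, every subsequential limit in law of $c_N|P(e^{ix})|^\gamma dx$ is mixed $2/\gamma$-stable. Every subsequential limit of the corresponding probability measures is a normalized mixed $2/\gamma$-stable measure.
\end{theorem}

\begin{proof}
Put $\beta=\gamma/\sqrt2$, $t=\log N$, $\ell=\sqrt t/N$, $r=e^{-\ell}$ and $p_k=\sum_je^{ik\theta_j}$. Define
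\[
L(x)=\sqrt2\log|P(e^{ix})|,\qquad L_r(x)=\sqrt2\log|P(re^{ix})|=-\sqrt2\,\Re\sum_{k\ge1}\frac{r^kp_ke^{-ikx}}k .
\]
With $\chi(y)=e^{-|y|/\ell}/(2\ell)$, put
\[
X(x)=\frac1\beta\log\int_\R\chi(x-y)e^{\beta L(y)}dy,\qquad C(x,y)=-\log|1-re^{i(x-y)}| .
\]
The measure $e^{\beta X}dx$ is the convolution of $|P|^\gamma dx$ with $\chi$, so the two have the same limits under any normalization. We will show that $\Delta(X,C)=o(t)$. On arcs of length one we have $C=K_t+O(\log t)$. As in Theorem \ref{th:log}(i), the free energy is then $b\sqrt2-1$, for $b>\sqrt2$, on non-empty open subsets of such arcs, and hence on all non-empty open sets. Theorem B will thus finish the proof.

For smooth real $g$ of mean zero on the circle, put $|g|_*^2=\sum_{k\ge1}k|\widehat g(k)|^2$. We use the bound $\E\exp\sum_jg(\theta_j)\le\exp|g|_*^2$ from \cite{J}. Suppose that $g_a$ is indexed by a subset of a fixed square, is $N^{O(1)}$-Lipschitz in $a$ for the supremum norm, and satisfies $|g_a|_*\le s$ with $s\ge1/N$. A union bound over a net of polynomial size gives
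\begin{equation}\label{eq:sup}
\E\sup_a\Big|\sum_jg_a(\theta_j)\Big|^2\lesssim ts^2 .
\end{equation}

\smallskip\emph{Step 1: $\E\|X-L_r\|_\infty=o(t)$.} Jensen's inequality gives $X\ge\chi*L$. The difference $\chi*L-L_r$ is a linear statistic with
\[
|g|_*^2\lesssim\sum_kk^{-1}\big((1+k^2\ell^2)^{-1}-e^{-k\ell}\big)^2\lesssim1,
\]
so its expected supremum is $O(\sqrt t)$.

In the other direction, $|1-re^{i\theta}|^2\ge r|1-e^{i\theta}|^2$ gives $L\le L_r+\sqrt t$. Let $\omega$ be the supremum of $|L_r(x)-L_r(y)|$ over $|x-y|\le\ell t^2$. By \eqref{eq:sup}, $\E\omega^2\lesssim t\log t$ and $\E\|L_r\|_\infty^2\lesssim t^2$. The function $\chi$ has mass $e^{-t^2}$ outside $[-\ell t^2,\ell t^2]$, so
\[
X-L_r\le\sqrt t+\omega+(2\|L_r\|_\infty-t^2/\beta)_++1 .
\]
The right side has expectation $o(t)$.

\smallskip\emph{Step 2: integration by parts.} Let
\[
\psi_x(\theta)=\frac{\sqrt2}N\Im\sum_{k\ge1}\frac{r^ke^{ik(\theta-x)}}k,\qquad D_x=\sum_j\psi_x(\theta_j)\,\partial_{\theta_j} .
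\]
Then $|\psi_x|\lesssim1/N$ and $|\psi_x'|\lesssim1/(N\ell)$. Put $H_x(\theta,y)=\frac12(\psi_x(\theta)-\psi_x(y))\cot\frac{\theta-y}2$, extended continuously to the diagonal. Summing geometric series gives
\begin{equation}\label{eq:H}
H_x(\theta,y)=\frac{\sqrt2}N\Re\sum_{k\ge1}\frac{r^ke^{-ikx}}k\Big(\frac{e^{ik\theta}+e^{iky}}2+\sum_{m=1}^{k-1}e^{im\theta+i(k-m)y}\Big).
\end{equation}
Integrate by parts against the eigenvalue density, which is proportional to $\prod_{j<m}|e^{i\theta_j}-e^{i\theta_m}|^2$. For $C^1$ functions $F$ of the angles we get
\begin{equation}\label{eq:loop}
\E D_xF=-\E F\sum_{j,m}H_x(\theta_j,\theta_m)=\E(L_r(x)-R_0(x))F,
\end{equation}
where, by \eqref{eq:H},
\[
R_0(x)=\frac{\sqrt2}N\Re\int_0^r\Big(\sum_{k\ge1}p_k\rho^ke^{-ikx}\Big)^2\frac{d\rho}\rho .
\]
By \eqref{eq:sup}, the supremum in $x$ of the modulus of the inner sum has mean square $O(t\rho^2/(1-\rho)^2)$. Hence $\E\|R_0\|_\infty\lesssim t/(N\ell)=\sqrt t$. By the chain rule, \eqref{eq:loop} gives \eqref{eq:stein} with $R=X-L_r+R_0$ and $\tau(x,z)=D_xX(z)$.

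\smallskip\emph{Step 3: $\E\|\tau-C\|_\infty=o(t)$.} Put $J(x,y)=\sqrt2\sum_jH_x(\theta_j,y)$. Away from the eigenangles, $D_xL(y)=J(x,y)-\psi_x(y)L'(y)$. The function $e^{\beta L}=|P|^\gamma$ is $C^1$ in all variables, and $|\chi'|\le\chi/\ell$. Integrating by parts in $y$ therefore gives
\[
\tau(x,z)=\int J(x,y)\,\nu_z(dy)+O\Big(\frac1{N\ell}\Big),\qquad\nu_z(dy)=\chi(z-y)e^{\beta(L(y)-X(z))}dy,
\]
where $\nu_z$ is a probability measure on $\R$.

The terms $e^{iky}/2$ in \eqref{eq:H} contribute exactly $C(x,y)$ to $J(x,y)$. The rest is a linear statistic of mean zero with
\[
|g|_*^2\lesssim N^{-2}\sum_mm\Big(\sum_{k\ge m}\frac{r^k}k\Big)^2\le N^{-2}\Big(\sum_kr^k\Big)^2\lesssim\frac1t .
\]
Thus $\E\|J-C\|_\infty=O(1)$.

It remains to replace $y$ by $z$. We have $|C(x,y)-C(x,z)|\le\log(1+c|y-z|/\ell)$, and Jensen's inequality gives
\[
\int\frac{|y-z|}{2\ell}\,\nu_z(dy)\le\log\int e^{|y-z|/(2\ell)}\nu_z(dy)\le\log2+\beta(\max L-\min X).
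\]
By Step 1, the right side has expectation $O(t)$. Concavity of the logarithm now yields $\E\|\tau-C\|_\infty=O(\log t)$. Hence $\Delta(X,C)=o(t)$, as required.
\end{proof}

\end{document}
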